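# Analytic Bergman kernels without a complex structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral projectors of a real analytic Bochner Laplacian with non-degenerate curvature have an analytic phase and an analytic symbol, up to an error $O(e^{-ck})$. The theorem is local, and needs neither a complex structure nor a global spectral gap. It gives exponentially accurate Bergman kernel asymptotics and Berezin–Toeplitz quantization on every compact prequantized symplectic manifold, and $e^{-c/\hbar}$ localization of magnetic eigenfunctions in every even dimension. We also disprove Zelditch's conjecture that exponential off-diagonal decay of Bergman kernels forces the metric to be analytic.

## 1. Introduction

Let $(M,g)$ be a connected Riemannian manifold of dimension $2n$. Let $L$ be a Hermitian line bundle with a unitary connection of curvature $-i\omega$. Let $E$ be a Hermitian bundle with a unitary connection and Hermitian endomorphisms $V,W$. All these data are smooth. On sections of $L^k\otimes E$, take any self-adjoint extension from $C_c^\infty$ of
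$$H_k=k^{-1}\nabla^*\nabla+V+k^{-1}W .$$
If $L$ is trivial, $k=1/\hbar$ may be real. Fix $I=[\lambda_-,\lambda_+]$ with $\lambda_-<\lambda_+$, and let $\Pi_k(x,y)$ be the kernel of $\Pi_k=1_I(H_k)$.

This class contains the Bergman kernels of positive holomorphic line bundles, their symplectic substitutes due to Guillemin–Uribe [GU] and Borthwick–Uribe [BU], and the projectors on higher Landau levels.

### Previous results

For holomorphic sections and analytic metrics, Rouby–Sjöstrand–Vũ Ngọc [RSV] and Deleporte [D] described the Bergman kernel up to $O(e^{-ck})$; see also [Cha1, DHS, HX]. These proofs depend on the complex structure. The phase is the polarized Kähler potential, and the amplitude is fixed by a reproducing property for holomorphic functions.

Without integrability, or for higher Landau levels, the best general results I know are expansions modulo $O(k^{-\infty})$ [DLM, MM2, Cha2, K2] and, given a spectral gap, the bound $|\Pi_k(x,y)|\le Ck^ne^{-c\sqrt k\,d(x,y)}$ [MM4, KMM, K2].

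Guedes Bonthonneau [GB] developed an abstract theory of analytic approximate projectors, starting from a given "projector phase". We prove that the actual spectral projectors are of this type.

### New results

If $\omega_y$ is non-degenerate, let $\pm iB_1(y),\dots,\pm iB_n(y)$, with $B_j>0$, be its eigenvalues relative to $g$. The *Landau levels* at $y$ are the numbers
$$\sum_j(2\alpha_j+1)B_j(y)+\mu,\qquad \alpha\in\mathbb N^n,\quad \mu\in\operatorname{spec}V(y).$$
Call $y$ *regular* if the data are real analytic near $y$, $\omega_y$ is non-degenerate, and $\lambda_\pm$ are not Landau levels at $y$.

**Theorem A.** *Let $y_*$ be regular. Let $m$ be the largest $|\alpha|$ among its Landau levels in $I$, with $m=0$ if there are none. Fix analytic coordinates and unitary frames near $y_*$. There are holomorphic functions $\Psi$ (scalar) and $\sigma_l$, $l\ge -m$ (matrix valued), on a fixed complex neighbourhood of $(y_*,y_*)$, with*
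$$|\sigma_l|\le C^{l+m+1}(l+m)!,$$
*such that, uniformly for $y$ near $y_*$,*
$$\Pi_k(x,y)=k^n\chi(x)\,e^{k\Psi(x,y)}\sum_{-m\le l<\eta k}k^{-l}\sigma_l(x,y)+O(e^{-ck}).\tag{1.1}$$
*Here $\chi$ is a cutoff with small support, equal to $1$ near $y_*$, and $\eta>0$ is small. The estimate holds in $L^2(M)$ in the variable $x$, and with all derivatives for $x$ in compact sets. Moreover:*

1. *$|\Pi_k(x,y)|\le Ck^ne^{-ck\,d(x,y)^2}$ for $y$ near $y_*$ and $x$ in a compact set.*
2. *$\Psi$ depends only on $g$ and $\nabla^L$, and $-i\Psi$ is a self-adjoint projector phase in the sense of [GB]. That is, $\Psi(x,y)$ is the critical value of $t\mapsto\Psi(x,t)+\Psi(t,y)$, and at real points $\Psi(x,x)=0$, $\Psi(y,x)=\overline{\Psi(x,y)}$ and $\operatorname{Re}\Psi\le-c|x-y|^2$.*
3. *If no Landau level at $y_*$ lies in $I$, all $\sigma_l$ vanish. If $m=0$, then $\sigma_0(y,y)=(2\pi)^{-n}B_1\cdots B_n\,1_I(V+\sum B_j)$.*

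By an *analytic symbol* we mean a function locally of the form $\sum_{0\le l<\eta k}k^{-l}b_l+O(e^{-ck})$, where $|b_l|\le C^{l+1}l!$ on a fixed complex neighbourhood and $\eta>0$ is small.

**Theorem B.** *Let $(M,\omega,J)$ be a compact real analytic almost Kähler manifold with prequantum bundle $L$. Let $\Pi_k$ be the Guillemin–Uribe projector, or the projector on the kernel of the spin$^c$ Dirac operator. Then Theorem A holds at every point, with $m=0$.*

*Put $T_f=\Pi_kf\Pi_k$. For analytic functions $f_1,f_2$ there is an analytic symbol $b$ with*
$$\|T_{f_1}T_{f_2}-T_b\|=O(e^{-ck}).$$

Every compact symplectic manifold has an analytic structure in which $\omega$ is analytic [KL]. Polar decomposition with respect to an analytic metric then gives an analytic $J$. So Theorem B applies to every compact prequantized symplectic manifold.

The next statement is immediate from Theorem A(3).

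**Corollary C.** *Let $K$ be a compact set of regular points at which no Landau level lies in $I$. Then $\sup_K|u|\le Ce^{-ck}\|u\|_{L^2}$ for all $u\in\operatorname{Ran}\Pi_k$.*

The known general rate for eigenfunctions was $e^{-c\sqrt k}$ [K2]. The rate $e^{-ck}$ was proved in [GRV] for the lowest eigenfunctions of a single non-degenerate analytic well in $\mathbb R^2$. Corollary C is a semiclassical relative of the analytic hypoellipticity theorems of Treves, Tartakoff, Métivier and Sjöstrand.

Zelditch conjectured that the Bergman kernels of a smooth positive metric are $O(e^{-ck})$ off the diagonal only if the metric is analytic. Christ [Chr] records the conjecture and proves it for weights on $\mathbb C^n$ that depend only on $\operatorname{Re}z$. It fails on every polarized manifold.

**Theorem D.** *Let $L$ be an ample line bundle on a compact complex manifold $M$, with an analytic positive metric $h_0$.*

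*(a) For each $o\in M$ there are smooth positive metrics, arbitrarily close to $h_0$ and not analytic at $o$, whose Bergman kernels satisfy $|\Pi_k(x,y)|\le Ck^ne^{-ck\,d(x,y)^2}$ for all $x,y,k$.*

*(b) For each compact totally disconnected $\mathcal Z\subset M$ there is a smooth positive metric with analytic singular support $\mathcal Z$ such that $\Pi_k(x,y)=O(e^{-c(t)k})$ on $\{d(x,y)\ge t\}$, with $c(t)>0$, for every $t>0$.*

*The volume form may be that of the curvature of either $h_0$ or the new metric.*

In (b), the set $\mathcal Z$ can have measure arbitrarily close to full.

### Method and credits

We rescale by $\epsilon=k^{-1/2}$ and expand the resolvent in $\epsilon$, as in [DLM, MM2]. A termwise estimate of the $j$-th coefficient gives $C^j(j!)^{3/2}$, whereas exponential accuracy requires $C^j(j!)^{1/2}$. Proving the latter bound (Proposition 4.1) is the main step.

The cancellations become visible after we flatten the stable and unstable manifolds of the complexified Hamiltonian flow. These manifolds appear in the work of Menikoff–Sjöstrand and Berman–Sjöstrand [BS]. Our flattening lemma refines one in [GB]. Complex normal forms for double characteristics go back to Kashiwara–Kawai–Oshima, and our norms are in the spirit of Boutet de Monvel–Krée.

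## 2. The local model

### Data

Fix $r>0$. A *datum* is a tuple $(g^{jl},A_j,\Gamma_j,V,W)$ of bounded holomorphic functions on $\{x\in\mathbb C^{2n}:|x|<2r\}$. The $g^{jl}=g^{lj}$ and $A_j$ are scalar, and the others are matrices. We require that $(g^{jl}(0))$ commute with the standard complex structure of $\mathbb R^{2n}$, and that
$$A=\tfrac12\sum_{j\le n}(x_j\,dx_{n+j}-x_{n+j}\,dx_j)+O(|x|^2).$$
Data form a complex affine Banach space. A datum is *real* if, at real points, $(g^{jl})$ is real and uniformly positive, $A$ is real, the $\Gamma_j$ are skew-Hermitian, and $V,W$ are Hermitian. Put $x=\epsilon Z$, $h=\epsilon^2$, and
$$H(\epsilon)=-\sum\nabla_j\,g^{jl}(\epsilon Z)\nabla_l+V(\epsilon Z)+\epsilon^2W(\epsilon Z),\qquad \nabla_j=\partial_{Z_j}-\frac i\epsilon A_j(\epsilon Z)+\epsilon\Gamma_j(\epsilon Z).$$

Around any $y$ close to $y_*$, the operator $H_k$ takes this form with $\epsilon=k^{-1/2}$. To see this, let $J_y$ be the complex structure in the polar decomposition of $\omega_y$ relative to $g_y$. Choose a unitary basis for $(\omega_y,J_y)$ that is analytic in $y$ and diagonalizes $g$ at $y_*$. Use the corresponding affine coordinates centred at $y$, and normalize $A$ by a quadratic gauge change. Finally conjugate by the square root of the volume density, which only changes $W$. The resulting real datum $\mathfrak d(y)$ extends holomorphically to complex $y$.

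From now on we fix a real datum $\mathfrak d_*$ with $(g^{jl}(0))=\operatorname{diag}(B_1,\dots,B_n,B_1,\dots,B_n)$, whose Landau levels avoid $\lambda_\pm$. It determines $m$ as in Theorem A. **All data lie in a small neighbourhood of $\mathfrak d_*$, and all constants are uniform there.**

### Fock representation

Put $\nu_j=(Z_j+iZ_{n+j})/\sqrt2$, $G=(2\pi)^{-n/2}e^{-Z^2/4}$, and
$$\mathsf a_j=\partial_{\bar\nu_j}+\nu_j/2,\qquad \mathsf b_j=\partial_{\nu_j}+\bar\nu_j/2 .$$
These are $2n$ independent annihilation operators with vacuum $G$. Identify $(\mathsf a^*)^\alpha(\mathsf b^*)^\beta G$ with the monomial $z^\alpha w^\beta$. Then $\mathsf a^*,\mathsf b^*,\mathsf a,\mathsf b$ become $z,w,\partial_z,\partial_w$. The monomials are orthogonal in $L^2(\mathbb R^{2n})$, with squared norms $\alpha!\beta!$. Functions are vector valued, and matrices are treated column by column.

Let $\mathcal F_d$ be the space of polynomials of degree $\le d$ in $(z,w)$. Equivalently, it consists of $G$ times the polynomials of degree $\le d$ in $Z$. The operators $Z_j$ and $\partial_{Z_j}$ map $\mathcal F_d$ to $\mathcal F_{d+1}$ with norm at most $C\sqrt{d+1}$.

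The generating function is $e^{s\cdot\mathsf a^*+t\cdot\mathsf b^*}G=e^{s\cdot\bar\nu+t\cdot\nu-s\cdot t}G$. Cauchy's inequalities at radius $\sqrt{d+1}$ give
$$|f(Z)/G(Z)|\le C^{d+1}e^{|Z|^2/8}\|f\|\qquad(f\in\mathcal F_d,\ Z\in\mathbb C^{2n}).\tag{2.1}$$
Setting $Z=0$ in the generating function shows that the Dirac mass has the expansion $\delta=(2\pi)^{-n/2}e^{-z\cdot w}$.

### Symbols

A polynomial operator of degree $\le d$ in $(Z,\partial_Z)$ has a top symbol, homogeneous of degree $d$ in $X=(x,\xi)$, obtained by $Z\mapsto x$, $\partial_Z\mapsto\xi$. A commutator with a scalar operator lowers the sum of the degrees by two. Its top symbol is the bracket $\{f_1,f_2\}=\partial_\xi f_1\cdot\partial_xf_2-\partial_xf_1\cdot\partial_\xi f_2$.

The symbols $z,w,\zeta,\theta$ of $z,w,\partial_z,\partial_w$ are linear coordinates on $\mathbb C^{4n}$, and $\Omega=d\xi\wedge dx=d\zeta\wedge dz+d\theta\wedge dw$. We need two Lagrangian subspaces:
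$$F=\{x=0\}=\{w=-\zeta,\ \theta=-z\},\qquad \Lambda_0=\{\xi=-x/2\}=\{\zeta=\theta=0\}.$$

Expand $H(\epsilon)=\sum\epsilon^jH_j$. The operator $H_j$ has degree $\le j+2$ and parity $(-1)^j$. Its top symbol is the Taylor term of degree $j+2$ of
$$p(x,\xi)=-\sum g^{jl}(x)(\xi_j-iA_j(x))(\xi_l-iA_l(x)).$$
Our normalization gives $H_0=2\sum B_{jl}z_j\partial_{z_l}+\operatorname{tr}B+V(0)$, where the matrix $B$ is close to $\operatorname{diag}(B_j)$.

## 3. The complex flow and the phase

The symbol $p$ vanishes to second order on $S=\{\xi=iA(x)\}$. This is a symplectic manifold, tangent at $0$ to $\{z=\zeta=0\}$. It consists of zeros of the Hamilton field $\{p,\cdot\}$. For $\mathfrak d_*$, the linearization of this field at $0$ is $\dot z_j=2B_jz_j$, $\dot\zeta_j=-2B_j\zeta_j$, $\dot w=\dot\theta=0$.

Each point of $S$ near $0$ therefore has strong unstable and strong stable manifolds of complex dimension $n$. They depend holomorphically on the point and on the datum, since Perron's construction obtains them by a contraction argument with holomorphic parameters. Their unions are $3n$-dimensional manifolds $\mathcal J_+$ and $\mathcal J_-$, tangent at $0$ to $\{\zeta=0\}$ and $\{z=0\}$ respectively.

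On $\mathcal J_\pm$ the flow converges locally uniformly, as $t\to\mp\infty$, to a holomorphic projection $\pi_\pm:\mathcal J_\pm\to S$. The flow preserves $p$ and $\Omega$, so
$$p|_{\mathcal J_\pm}=0,\qquad \Omega|_{\mathcal J_\pm}=\pi_\pm^*(\Omega|_S).$$
Hence $\mathcal J_\pm$ are coisotropic, and their null leaves are the fibres of $\pi_\pm$.

**Lemma 3.1.** *There is a germ of canonical transformation $\kappa(X)=X+O(|X|^2)$, holomorphic in $X$ and in the datum, with*
$$\kappa\{\zeta=0\}=\mathcal J_+,\qquad\kappa\{z=0\}=\mathcal J_-,\qquad\kappa(F)=F.$$
*In particular, every monomial of $p\circ\kappa$ contains some $z_i$ and some $\zeta_j$.*

*Proof.* Write $\mathcal J_+=\{\zeta=f(z,w,\theta)\}$ and put $\zeta'=\zeta-f$. The brackets $\{\zeta_i',\zeta_j'\}$ vanish on $\mathcal J_+$ and do not depend on $\zeta$, so they vanish identically.

The commuting fields $\{\zeta_i',\cdot\}$ are transverse to $\mathcal J_-$. Define $z'$ by $\{\zeta_i',z_j'\}=\delta_{ij}$ and $z'|_{\mathcal J_-}=0$. The brackets $\{z_i',z_j'\}$ are invariant under these fields and vanish on $\mathcal J_-$, so they vanish too.

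The $2n$ Hamilton fields of $z',\zeta'$ commute and are transverse to $F$. Define $w',\theta'$ to be invariant under them, with $w'=-\zeta'$ and $\theta'=-z'$ on $F$. The primed functions agree with the unprimed ones to first order at $0$, so they are coordinates.

By the Jacobi identity, the brackets among $w',\theta'$ depend only on $(w',\theta')$. Thus $\Omega=d\zeta'\wedge dz'+\Omega'$, where $\Omega'$ is a form in $(w',\theta')$ alone. Restricting to the Lagrangian $F$ gives $\Omega'=d\theta'\wedge dw'$. Take $\kappa^{-1}=(z',w',\zeta',\theta')$. ∎

Consider the Lagrangian relation
$$\mathcal C=\{(X,Y)\in\mathcal J_+\times\mathcal J_-:\pi_+X=\pi_-Y\}=\{(\kappa(z,w,0,\theta),\ \kappa(0,w,\zeta,\theta))\}.$$
Here $Y\in F$ exactly when $\theta=0$ and $\zeta=-w$. In that case $X$ ranges over $\kappa(\Lambda_0)$, which is a graph over $x$. The same computation on tangent spaces shows that the base points $(x,y)$ of $(X,Y)$ are coordinates on $\mathcal C$. Therefore
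$$\mathcal C=\{(x,\partial_x\Psi;\ y,-\partial_y\Psi)\}$$
for a holomorphic $\Psi$. Since $\mathcal C$ contains the diagonal of $S$, we can normalize $\Psi(x,x)=0$. Put $\psi=\Psi(\cdot,0)$. Then
$$\kappa(\Lambda_0)=\operatorname{graph}d\psi,\qquad\psi(x)=-x^2/4+O(|x|^3).\tag{3.1}$$

We now check Theorem A(2). The relation $\mathcal C$ depends only on $p$, and is covariant under changes of coordinates and gauge. So (3.1), applied at each centre $y$, gives $\operatorname{Re}\Psi\le-c|x-y|^2$. For real data, the map $(x,\xi)\mapsto(\bar x,-\bar\xi)$ reverses the flow and exchanges $\mathcal J_\pm$. This gives the Hermitian symmetry.

Finally, let $(X,Y)\in\mathcal C$ lie over $(x,y)$, and let $s=\pi_+X$ lie over $t$. Both $(X,s)$ and $(s,Y)$ belong to $\mathcal C$. Hence $t$ is the critical point of $\Psi(x,t)+\Psi(t,y)$, and the critical value has the same differential as $\Psi(x,y)$. Both vanish on the diagonal, so they are equal.

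## 4. The resolvent estimate

Let $\gamma$ be the circle with diameter $I$. For $\lambda\in\gamma$, write $(\lambda-H(\epsilon))^{-1}=\sum\epsilon^jR_j(\lambda)$ as a formal series of operators on polynomials:
$$R_0=(\lambda-H_0)^{-1},\qquad R_j=\sum_{\substack{i_1+\dots+i_s=j\\ i_1,\dots,i_s\ge1}}R_0H_{i_s}R_0\cdots H_{i_1}R_0.\tag{4.1}$$

**Proposition 4.1.** *These operators exist, $R_j\mathcal F_d\subset\mathcal F_{d+3j}$, and*
$$\|R_j(\lambda)f\|\le C^{d+j+1}\sqrt{j!}\,\|f\|\qquad(f\in\mathcal F_d,\ \lambda\in\gamma).$$

*Proof.* **Step 1: norms.** Write $\mathbf z=(z,w)$. For $f=\sum f_\alpha\mathbf z^\alpha$ and $Q=\sum Q_{\alpha\beta}\mathbf z^\alpha\partial_{\mathbf z}^\beta$, put
$$|f|_N=\sum|f_\alpha|N^{|\alpha|/2},\qquad|Q|_N=\sum|Q_{\alpha\beta}|N^{(|\alpha|+|\beta|)/2}.$$
If $\deg f\le N$, then
$$|Qf|_N\le|Q|_N|f|_N,\qquad\|f\|\le|f|_N\le e^{nN}\|f\|.\tag{4.2}$$
The last inequality is Cauchy–Schwarz.

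Let $Q,Q'$ have degrees $\le d,d'$. In the Leibniz formula for $QQ'$, the terms with $s$ contractions have total norm at most $(dd'/N)^s|Q|_N|Q'|_N/s!$. Thus $|QQ'|_N\le e^{dd'/N}|Q|_N|Q'|_N$. If $Q$ is scalar and $d'\le N$, the terms with $s=0$ cancel in the commutator, and convexity of the exponential gives
$$|[Q,Q']|_N\le2e^d\,\frac{d'}N\,|Q|_N|Q'|_N.\tag{4.3}$$

Multiplying one factor at a time, a product of $d\le N$ factors $Z_i,\partial_{Z_i}$ has norm at most $(C\sqrt N)^d$. Cauchy's inequalities for the datum then give
$$|H_j|_N\le C^{j+1}N^{j/2+1}\qquad(N\ge j+2).\tag{4.4}$$

**Step 2: the model resolvent.** Let $\mathcal N=z\cdot\partial_z$. Uniformly in $N$ and $\lambda\in\gamma$,
$$|(1+\mathcal N)R_0f|_N\le C|f|_N.\tag{4.5}$$
For $\mathfrak d_*$ this is clear, since $H_0$ is diagonal on monomials. A small change of datum changes $H_0f$ by at most a small multiple of $|(1+\mathcal N)f|_N$. So a Neumann series gives (4.5) in general.

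The operator $R_0$ preserves the bidegree in $(z,w)$. The same Neumann series shows:

(∗) *On terms of $z$-degree $>m$, $R_0(\lambda)$ is holomorphic on the closed disc bounded by $\gamma$. If no Landau level lies in $I$, this holds in every degree.*

**Step 3: quantizing $\kappa$.** Put $\kappa_t(X)=t^{-1}\kappa(tX)$, so that $\kappa_0=\mathrm{id}$. Let $\mathcal E$ be the Euler field. The field $\kappa_*\mathcal E-\mathcal E$ preserves $\Omega$, so it is the Hamilton field of a holomorphic function $\phi=O(|X|^3)$. Differentiation shows that $\kappa_t$ is the flow of the time-dependent Hamiltonian $\phi_t(X)=t^{-3}\phi(tX)$. Since $\kappa_t$ preserves the Lagrangian $F$, we have $\phi|_F=0$.

For $j\ge1$, define $\Phi_j$ from the Taylor term of degree $j+2$ of $\phi$, replacing $\xi^\beta x^\alpha$ by $\partial_Z^\beta\circ Z^\alpha$. Then $\Phi_j$ is scalar and satisfies the bound (4.4). Also $\Phi_j\delta=0$, because $\alpha\neq0$ in each term. Define formal series in $\epsilon$ by
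$$\Phi^t=\sum_{j\ge1}t^{j-1}\epsilon^j\Phi_j,\qquad\partial_tU^t=-\Phi^tU^t,\qquad U^0=1,\qquad U=U^1.$$
Then $U\delta=\delta$.

The term with $s$ factors in the Dyson series of $U^{\pm1}$ is integrated over a simplex of volume $1/s!$. Consequently, for $N\ge\deg f+3j+2$, the $j$-th coefficients satisfy
$$|(U^{\pm1})_jf|_N\le C^jN^{j/2}\sum_s\frac{N^s}{s!}\,|f|_N\le C^je^NN^{j/2}|f|_N.\tag{4.6}$$

**Step 4: the conjugated operator.** We have
$$\widetilde H:=U^{-1}H(\epsilon)U=\sum_{s\ge0}\int_{1>t_1>\dots>t_s>0}\operatorname{ad}\Phi^{t_s}\cdots\operatorname{ad}\Phi^{t_1}\,H(\epsilon)\,dt.$$
The Taylor series of $p\circ\kappa$ is given by the same formula with Poisson brackets. Hence $\widetilde H_0=H_0$, and the coefficient $\widetilde H_j$ has degree $\le j+2$ and parity $(-1)^j$. Its top symbol is the Taylor term of degree $j+2$ of $p\circ\kappa$.

Let $j\ge1$ and $N\ge j+2$. By (4.3), each commutator with $\Phi_i$ occurring in $\widetilde H_j$ costs a factor at most $(j+2)C^iN^{i/2}$. There are at most $2^j$ choices of indices, and $(j+2)^s/s!\le e^{j+2}$. Thus
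$$|\widetilde H_j|_N\le C^jN^{j/2+1}.\tag{4.7}$$

By Lemma 3.1 and parity, we can split the normally ordered expression of $\widetilde H_j$ as
$$\widetilde H_j=\sum_iQ_i\partial_{z_i}+Q',\qquad\deg Q'\le j,$$
where the sum collects the monomials of degree $j+2$. From (4.7), $|Q_i|_N\le C^jN^{(j+1)/2}$. Using (4.7) at the value $j+2$, we also get
$$|Q'|_N\le\Big(\frac N{j+2}\Big)^{j/2}|Q'|_{j+2}\le C^jN^{j/2}.$$
Now $\sum_i|\partial_{z_i}f|_N=N^{-1/2}|\mathcal Nf|_N$. Together with (4.5), this gives the key inequality
$$|\widetilde H_jR_0f|_N\le C^jN^{j/2}|f|_N\qquad(\deg f\le N,\ j+2\le N).\tag{4.8}$$

**Step 5: conclusion.** Take $N=d+3j+2$, so that every intermediate polynomial has degree at most $N$. Let $\widetilde R$ be the formal resolvent of $\widetilde H$. By (4.8) and the analogue of (4.1), its $i$-th coefficient costs at most $C^{i+1}N^{i/2}$ for $i\le j$. Since $R=U\widetilde RU^{-1}$, (4.6) and (4.2) give $\|R_jf\|\le C^NN^{j/2}\|f\|$. Finally $N^j\le e^Nj!$. ∎

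## 5. The formal kernel

Put $P_j=\frac1{2\pi i}\oint_\gamma R_j\,d\lambda$, and define $\widetilde P_j$ in the same way from $\widetilde R_j$. Each of our operators changes degrees by a bounded amount. They therefore extend, with the identities between them, to formal power series in $(z,w)$.

By (4.1) and (∗), $P_j$ kills monomials of $z$-degree $>m+3j$. Call a series *balanced* if it contains only monomials $z^\alpha w^\beta$ with $|\alpha|=|\beta|$. On a balanced series, $P_j$ sees only the part of degree $\le2m+6j$. Since $\delta$ is balanced, Proposition 4.1 gives
$$K_j:=P_j\delta\in\mathcal F_{2m+9j},\qquad\|K_j\|\le C^{j+1}\sqrt{j!}.\tag{5.1}$$

**Proposition 5.1.** *As formal series in $\epsilon$, with $x=\epsilon Z$ and $h=\epsilon^2$,*
$$\sum_j\epsilon^jK_j(Z)=e^{\psi(x)/h}\sum_{l\ge-m}h^l\sigma_l(x).$$
*The $\sigma_l$ are holomorphic on a fixed neighbourhood of $0$ and in the datum. They satisfy $|\sigma_l|\le C^{l+m+1}(l+m)!$, and $\sigma_l=O(|x|^{-2l})$ for $l<0$.*

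*Proof.* Let $\mathcal A$ be the space of series $\sum_{j\ge0}\epsilon^jq_j(Z)$ in which $q_j$ is a polynomial of degree $\le j+2m$ and parity $(-1)^j$. These are exactly the series $\sum\sigma_{l\alpha}h^lx^\alpha$ with $l\ge-m$ and $2l+|\alpha|\ge0$.

We first show that $\widetilde P\delta\in G\mathcal A$. A monomial of $\widetilde H_i$ changes the bidegree by a vector of $\ell^1$ norm at most $i$. Indeed, either it has degree $\le i$, or it has degree $i+2$ and contains both a $z$ and a $\partial_z$.

Split $\widetilde R_j\delta$ according to the sequence of bidegrees visited. Each sequence starts on the diagonal. By (∗), it contributes to the contour integral only if it visits some $(d_1,d_2)$ with $d_1\le m$. If this happens after total order $j'$, then $d_2-d_1\le j'$, so $d_1+d_2\le2m+j'$. The final degree is therefore at most $2m+j$. The parity is correct because $\delta$ is even.

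Next we show that $U(G\mathcal A)\subset e^{\psi/h}\mathcal A$. By (3.1), the function $\psi_t(x)=t^{-2}\psi(tx)$ generates $\kappa_t(\Lambda_0)$. Hence $\partial_t\psi_t+\phi_t(x,d\psi_t)=0$; the additive constant vanishes, as one sees at $x=0$. For $q\in\mathcal A$, the series $q^t=e^{-\psi_t/h}U^t(Gq)$ solves
$$\partial_tq^t=-h^{-1}\big[\partial_t\psi_t+\phi_t(x,h\partial_x+d\psi_t)\big]q^t,$$
with the ordering that defines $\Phi_j$. In the bracket, the terms containing neither $h$ nor $h\partial_x$ cancel. All terms have order at least three in $\epsilon$. So the operator on the right preserves $\mathcal A$ and raises the order in $\epsilon$. Picard iteration gives $q^1\in\mathcal A$.

Since $U^{-1}\delta=\delta$, we conclude that $P\delta=U\widetilde P\delta=e^{\psi/h}\sum\epsilon^jq_j$, with the sum in $\mathcal A$.

It remains to estimate the coefficients. Let $j\ge1$, and let $Z$ be complex with $|Z|\le\sqrt j$. The function $\exp(-\epsilon^{-2}\psi(\epsilon Z)-Z^2/4)$ is holomorphic in $\epsilon$ and bounded by $C^j$ for $|\epsilon|\le c/\sqrt j$. So its $i$-th Taylor coefficient is at most $C^jj^{i/2}$ for $i\le j$. With (2.1) and (5.1), this gives $|q_j(Z)|\le C^jj^{j/2}$. For $j=2l+|\alpha|$, Cauchy's inequalities in $Z$ then yield
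$$|\sigma_{l\alpha}|\le C^jj^l\le C^je^j(l+m)!.$$
Summing over $\alpha$ on a small polydisc proves the bound. Each $\sigma_{l\alpha}$ is holomorphic in the datum, because $\psi$ and the $K_j$ are. ∎

## 6. The true kernel

Let the datum be real. Let $H$ be a self-adjoint operator on a Hilbert space containing $L^2(\{|Z|<r/\epsilon\})$, which agrees with $H(\epsilon)$ on smooth functions compactly supported in this ball. Put $\Pi=1_I(H)$, and let $\Pi(\cdot,0)$ represent the functional $u\mapsto(\Pi u)(0)$.

Fix a cutoff $0\le\chi\le1$ with small support, equal to $1$ near $0$. We write $\chi$ for $\chi(\epsilon Z)$.

**Proposition 6.1.** *Fix $\eta>0$ small and put $N=\lfloor\eta/\epsilon^2\rfloor$. For small $\epsilon$,*
$$\Big\|\Pi(\cdot,0)-\chi\,e^{\psi(\epsilon Z)/\epsilon^2}\sum_{-m\le l<N}\epsilon^{2l}\sigma_l(\epsilon Z)\Big\|\le Ce^{-cN}.$$

*Proof.* The constants below do not depend on $\eta$.

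**Step 1: holomorphic extension.** We claim that every $u\in\operatorname{Ran}\Pi$ with $\|u\|\le1$ extends holomorphically to $|Z|<3\sqrt N$, with
$$|u(Z)|\le e^{C_0N}.\tag{6.1}$$
Put $\rho=C'\sqrt N$ and $\mu=\epsilon\rho$. On the unit ball of $\mathbb R^{2n+2}$, consider
$$\tilde u(Y,s,t)=e^{i\rho^2s}\big(\cosh(t\rho\sqrt{H+\rho^2})\,u\big)(\rho Y).$$
Its $L^2$ norm is at most $Ce^{2\rho^2}$. With $\nabla_j'=\partial_{Y_j}-\mu^{-1}A_j(\mu Y)\partial_s+\mu\Gamma_j(\mu Y)$, it solves
$$\Big(\partial_t^2+\partial_s^2+\sum\nabla_j'\,g^{jl}(\mu Y)\nabla_l'+iV(\mu Y)\partial_s-\mu^2W(\mu Y)\Big)\tilde u=0.$$

For $0<\mu\le r$, this system is uniformly elliptic, and its coefficients are uniformly bounded on a fixed complex neighbourhood. By analytic elliptic regularity [MN], $\tilde u$ extends to a complex ball of fixed radius $c_0$, where it is bounded by $C\|\tilde u\|$. Choose $C'=3/c_0$, and then $\eta$ so small that $\mu\le r$. This proves (6.1). We may assume $C_0\ge4$.

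**Step 2: a polynomial substitute for $\delta$.** There is a real radial $\delta_N\in\mathcal F_{CN}$, with $\|\delta_N\|\le CN^n$, such that
$$\Big|u(0)-\int u\,\delta_N\Big|\le Ce^{-N/6}\tag{6.2}$$
for all $u$ in the unit ball of $L^2(\mathbb R^{2n})$ that have an extension satisfying (6.1).

To construct it, take an Ehrenpreis cutoff $\chi_N$, equal to $1$ on $|Z|\le\sqrt N$ and supported in $|Z|\le2\sqrt N$, with $|\partial^\alpha\chi_N|\le(C\sqrt N)^{|\alpha|}$ for $|\alpha|\le N$. Cauchy's inequalities and $N$ integrations by parts give
$$|\widehat{\chi_NuG}(\xi)|\le(C_1\sqrt N/|\xi|)^N.$$
Put $\Xi=eC_1\sqrt N$ and $\mathcal D(Z)=(2\pi)^{-2n}\int_{|\xi|\le\Xi}e^{iZ\cdot\xi}d\xi$. By Fourier inversion,
$$u(0)=\int\chi_NuG\mathcal D+O(N^ne^{-N}).$$
Removing $\chi_N$ costs $O(N^ne^{-N/5})$, by the decay of $G$.

Replacing $\mathcal D$ by its Taylor polynomial of degree $<N'$ changes $G\mathcal D$ by at most $CN^n(C\Xi/\sqrt{N'})^{N'}$ in $L^2$. This is $O(e^{-N})$ if $N'$ is a large fixed multiple of $N$. Let $\delta_N$ be $G$ times that polynomial. Then (6.2) holds.

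By (2.1), estimate (6.2) applies to $C^{-d-1}f$ for every unit vector $f\in\mathcal F_d$. So the projection of $\delta_N-\delta$ on $\mathcal F_d$ has norm at most $C^{d+1}e^{-N/6}$. Radial functions are balanced, and therefore
$$\|P_j\delta_N-K_j\|\le C^{j+1}\sqrt{j!}\,e^{-N/6}.\tag{6.3}$$
For small $\eta$ we have $\chi=1$ on $|Z|<3\sqrt N$. Applying (6.2) to $\chi u$, with $u\in\operatorname{Ran}\Pi$, gives
$$\|\Pi(\cdot,0)-\Pi(\chi\delta_N)\|\le Ce^{-N/6}.\tag{6.4}$$

**Step 3: an approximate resolvent.** Put $v=\chi\delta_N$ and $u_\lambda=\chi\sum_{j<N}\epsilon^jR_j(\lambda)\delta_N$. For $j<N$ we have $R_j\delta_N\in\mathcal F_{CN}$ and $\|R_j\delta_N\|\le C^NN^{j/2}$. The formal resolvent identity gives
$$v-(\lambda-H)u_\lambda=\sum_{j<N}\epsilon^j\Big(\chi\Big(H(\epsilon)-\sum_{i<N-j}\epsilon^iH_i\Big)+[H(\epsilon),\chi]\Big)R_j\delta_N.$$

Put $l=N-j$. The operator in parentheses has order at most two, and its coefficients are bounded by $C^{l+1}\epsilon^l\langle Z\rangle^{l+2}$. For the first term this is Taylor's formula. The commutator has bounded coefficients supported where $|\epsilon Z|\ge c$, so it obeys the same bound. Moreover $\|\langle Z\rangle^{l+2}\partial^\alpha f\|\le(CN)^{l/2+2}\|f\|$ for $f\in\mathcal F_{CN}$ and $|\alpha|\le2$. Hence
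$$\|u_\lambda\|\le C^N,\qquad\|(\lambda-H)u_\lambda-v\|\le C^N\eta^{N/2}\qquad(\lambda\in\gamma).\tag{6.5}$$

**Step 4: Cauchy's formula without a spectral gap.** Divide $u_\lambda$ and $v$ by $C^N$, and put $\tau=\eta^{N/6}$. The bounds in (6.5) become $1$ and $\tau^3$. Let $\mathbf 1_\pm$ be the spectral projectors of $H$ for the $\tau^2$-neighbourhoods of $\lambda_\pm$.

On the range of $1-\mathbf 1_+-\mathbf 1_-$, the resolvent along $\gamma$ is bounded by $\tau^{-2}$. So that component of $\Pi v-\frac1{2\pi i}\oint u_\lambda\,d\lambda$ is $O(\tau)$.

Taking $\lambda=\lambda_\pm$ in (6.5) gives $\|\mathbf 1_\pm v\|\le2\tau^2$. Using (6.5) again, $\|\mathbf 1_\pm u_\lambda\|=O(\tau)$ when $|\lambda-\lambda_\pm|\ge\tau$. The remaining arc has length $O(\tau)$. So the other two components are $O(\tau)$ as well.

Undoing the normalization, we obtain for small $\eta$
$$\Big\|\Pi(\chi\delta_N)-\chi\sum_{j<N}\epsilon^jP_j\delta_N\Big\|\le C^N\eta^{N/6}\le e^{-N}.$$
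Also $\sum_{j<N}(C\epsilon)^j\sqrt{j!}\le2$ for small $\eta$. So (6.3) and (6.4) give
$$\Big\|\Pi(\cdot,0)-\chi\sum_{j<N}\epsilon^jK_j\Big\|\le Ce^{-N/6}.\tag{6.6}$$

**Step 5: resummation.** Let $\mathcal K(t,Z)=e^{\psi(tZ)/t^2}\sum_{l<N}t^{2l}\sigma_l(tZ)$. For $|Z|\le\sqrt N$, this function is holomorphic in $t$ and bounded by $C^N$ on $|t|\le c/\sqrt N$. By Proposition 5.1, its Taylor coefficients of order $j<N$ are the $K_j(Z)$. Thus
$$\Big|\mathcal K(\epsilon,Z)-\sum_{j<N}\epsilon^jK_j(Z)\Big|\le C^N\eta^{N/2}\qquad(|Z|\le\sqrt N).$$
On the rest of the support of $\chi$, both terms are $O(e^{-|Z|^2/8})$. For the first term this follows from (3.1) and Proposition 5.1, and for the second from (2.1) and (5.1). Together with (6.6), this proves the proposition. ∎

*Proof of Theorem A.* Apply Proposition 6.1 to $\mathfrak d(y)$, and undo the changes of variables, gauge and density. The phase becomes $\Psi(x,y)$, by the covariance of $\mathcal C$. The amplitudes are holomorphic in $(x,y)$, because $\mathfrak d(y)$ is holomorphic in $y$. Changing the cutoff costs $O(e^{-ck})$. This proves (1.1) in $L^2$.

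Interior elliptic estimates on $\operatorname{Ran}\Pi_k$ bound each derivative of $\Pi_k(x,y)$ by a power of $k$ on compact sets. The main term of (1.1) obeys such bounds too. Interpolation gives (1.1) with all derivatives.

Assertion (2) was proved in Section 3. Assertion (1) follows from it, since the amplitude is $O((1+k|x-y|^2)^m)$.

If no Landau level lies in $I$, then all $P_j$ vanish by (∗). If $m=0$, then $K_0(0)=(2\pi)^{-n}1_I(V+\sum B_j)$, and the volume density at the centre of our coordinates is $(B_1\cdots B_n)^{-1}$. This proves (3). ∎

## 7. Proof of Theorem B

Here $B_j=1$, and we take $I=[-1,1]$. In the Guillemin–Uribe case, $H_k=k^{-1}\nabla^*\nabla-n$. In the Dirac case, $H_k=k^{-1}D_k^2$ has the required form by the Lichnerowicz formula, with $V=2q-n$ on $(0,q)$-forms.

The spectrum of $kH_k$ lies in $[-C,C]\cup[2k-C,\infty)$ in the first case, and in $\{0\}\cup[2k-C,\infty)$ in the second [MM1]. So $\Pi_k=1_I(H_k)$ for large $k$. Every point is regular, $m=0$, and $\sigma_0(y,y)\ne0$.

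We use the following published facts.

- **Smooth calculus** [MM3, ILMM, K1]. There are smooth functions $b_l$ with $\|T_{f_1}T_{f_2}-\sum_{l<N}k^{-l}T_{b_l}\|=O(k^{-N})$ for every $N$.
- **Analytic stationary phase** [Sj, Théorème 2.8 and Remarque 2.10]. Let $\varphi(x,t)$ be analytic and vanish to second order at $t=0\in\mathbb R^d$, with $\operatorname{Re}\varphi\le-c|t|^2$. If $a$ is an analytic symbol, so is $k^{d/2}\int e^{k\varphi}a\,dt$, the integral being taken near $0$.
- **Inversion** [Sj, Théorème 4.5]; see also [DHS, §3]. Let $\varphi(x,y)\asymp-|x-y|^2$ be analytic, and let $a$ be an analytic symbol with nonvanishing leading term. Then $f\mapsto k^n\int e^{k\varphi}af\,dy$, with $y\in\mathbb R^{2n}$ near $x$, is invertible on germs of formal analytic symbols.

For an operator $Q=\Pi_kQ\Pi_k$, put $\beta(Q)(x)=k^{-n}\operatorname{tr}Q(x,x)$. Then $|\beta(Q)|\le C\|Q\|$.

Suppose $Q$ is a finite product of Toeplitz operators with analytic symbols. By Theorem A, $\beta(Q)$ is, up to $O(e^{-ck})$, an integral with phase
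$$\Psi(x,y_1)+\Psi(y_1,y_2)+\dots+\Psi(y_s,x).$$
Stationary phase applies at $y_1=\dots=y_s=x$, so $\beta(Q)$ is an analytic symbol.

The map $\mathcal B:f\mapsto\beta(T_f)$ satisfies the hypotheses of the inversion theorem, with $\varphi=2\operatorname{Re}\Psi$. It is also injective on smooth formal series, since its leading term is multiplication by a nonvanishing function. Now $\mathcal B(\sum k^{-l}b_l)=\beta(T_{f_1}T_{f_2})$ as formal series. Hence $\sum k^{-l}b_l$ is a formal analytic symbol near each point, and so on $M$ by compactness.

Let $b=\sum_{l<\eta k}k^{-l}b_l$ and $Q=T_{f_1}T_{f_2}-T_b$. Then $\|Q\|=O(k^{-\infty})$. So $\beta(Q^*Q)$ is an analytic symbol whose coefficients all vanish, and it is $O(e^{-ck})$. Integrating over $M$ shows that the Hilbert–Schmidt norm of $Q$ is exponentially small. ∎

## 8. Proof of Theorem D

Let $g$ be the Kähler metric of either curvature form, and put $H_k=2k^{-1}\bar\partial^*\bar\partial=k^{-1}\nabla^*\nabla-\sum B_j$. By the Kodaira–Hörmander estimate, its nonzero spectrum is bounded away from $0$ for large $k$. So the Bergman projector is $1_I(H_k)$ for a small interval $I$ around $0$, and every point where the metric is analytic is regular.

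We use the standard mean value inequality for holomorphic sections and smooth metrics:
$$|u(x)|^2\le Ck^n\int_{B(x,k^{-1/2})}|u|^2.\tag{8.1}$$
It implies $\Pi_k(y,y)\le Ck^n$.

**(a)** Embed $M$ in projective space with $o=[1:0:\dots:0]$. The function $q=1-|X_0|^2/|X|^2$ is analytic and nonnegative. Its only zero is $o$, and this zero is non-degenerate. Take the metric
$$h_0\exp(-\tau e^{-1/q}),\qquad\tau>0\text{ small}.$$
It is smooth and positive. It is analytic except at $o$, where the perturbation is flat but not identically zero. We claim that, for all $y$ and all $t\ge0$,
$$\int_{d(x,y)\ge t}|\Pi_k(x,y)|^2\,dx\le Ck^n\big(e^{-ckt^2}+e^{-ck\,d(y,o)^2}\big).\tag{8.2}$$
For $y$ outside a neighbourhood of $o$, this follows from Theorem A.

Near $o$, use coordinates centred at $o$. On the complex ball of radius $c|y|$ about a real point $y\ne0$ we have $|q-q(y)|\le q(y)/2$. Hence $\operatorname{Re}(1/q)\ge c|y|^{-2}$ there. So each derivative of $e^{-1/q}$ is bounded on these balls, uniformly in $y$.

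Let $\ell$ be a small fixed multiple of $|y|$, and replace the datum centred at $y$ by
$$\big(g^{jl}(\ell x),\ \ell^{-1}A_j(\ell x),\ 0,\ V(\ell x),\ \ell^2W(\ell x)\big).$$
The operator $H(\epsilon)$ is unchanged if we also replace $\epsilon$ by $\epsilon/\ell$. As $y\to o$, the new data converge uniformly on $|x|<2$ to the datum with the constant metric, field and potential of the point $o$.

Proposition 6.1 therefore applies with uniform constants and $N=\lfloor\eta k\ell^2\rfloor$, provided $k\ell^2$ is large. This gives (8.2). If $k\ell^2$ is bounded, or $y=o$, then (8.2) follows from $\Pi_k(y,y)\le Ck^n$.

From (8.1) and (8.2),
$$|\Pi_k(x,y)|\le Ck^n\big(e^{-ck\,d(x,y)^2}+e^{-ck\,d(y,o)^2}\big).$$
The left side is symmetric in $x$ and $y$. We may thus assume $d(y,o)\ge d(x,o)$, and then $d(y,o)\ge d(x,y)/2$. This proves (a).

**(b)** By Whitney's approximation theorem, there is a smooth function $f$ that is flat on $\mathcal Z$, and positive and analytic off $\mathcal Z$. Since $\mathcal Z$ has empty interior, the metric $h_0e^{-\tau f}$ has analytic singular support exactly $\mathcal Z$.

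Fix $y_*\in M$ and $t>0$. The set $\mathcal Z$ has a basis of relatively open and closed sets. So there is a cutoff $0\le\chi\le1$, equal to $1$ near $y_*$ and supported in $B(y_*,t/4)$, with $\operatorname{supp}d\chi\cap\mathcal Z=\emptyset$.

For $y$ near $y_*$, put $u=(1-\chi)\Pi_k(\cdot,y)$. Theorem A(1), applied at the points of $\operatorname{supp}d\chi$, gives $\|\bar\partial u\|=O(e^{-ck})$. By the spectral gap, $\|u-\Pi_ku\|=O(e^{-ck})$. Since $u$ vanishes near $y$, (8.1) yields
$$\int(1-\chi(x))\,|\Pi_k(x,y)|^2\,dx=(\Pi_ku)(y)=O(e^{-ck}).$$
A second use of (8.1), together with the compactness of $M$, proves (b). ∎

These examples are analytic on a dense open set. I do not know whether exponential decay forces that weaker property.
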